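\documentclass[a4paper]{amsart}

\usepackage{amssymb}
\usepackage{mathrsfs}

\newcommand{\iso}{\cong}
\newcommand{\tensor}{\otimes}
\newcommand{\defterm}[1]{\textit{#1}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cj}[2]{{}^{#1}\!#2}

\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Ho}{H}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\rad}{rad}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
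\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title{Singular equivalence and abelian defect groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if two blocks of finite group algebras are singularly
equivalent of Morita type with level, and one of them has abelian
defect groups, then their defect groups and their fusion systems are
isomorphic.  This applies in particular to Morita equivalences and
derived equivalences over an algebraically closed field.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{sec:introduction}

We work over an algebraically closed field $k$ of characteristic
$p>0$, and all groups are finite.

To a block $B$ of a group algebra $kG$, Brauer associated a
$p$-subgroup $D$ of~$G$, unique up to conjugacy, called a
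\defterm{defect group} of~$B$.  The block also gives rise to a fusion
system on~$D$.  If $D$ is abelian, then this fusion system amounts to a
$p'$-subgroup $W$ of $\Aut(D)$, called the \defterm{inertial quotient}.
Brou\'e's abelian defect group conjecture predicts that in this case
$B$ is derived equivalent to a twisted group algebra of $D \rtimes W$.

Both $D$ and $W$ are defined in terms of the group~$G$, and it is an
old problem to decide how much of them can be seen in the algebra $B$
alone; see~\cite{ns} for an account.  When $G$ is a $p$-group, this is
the modular isomorphism problem, which has a negative answer for
nonabelian groups~\cite{gmr}.  This leaves two natural questions.
Suppose that $B$ has abelian defect groups, and that $B'$ is a block of
another group which is Morita equivalent or derived equivalent to~$B$.
\begin{enumerate}
\item Are the defect groups of $B'$ abelian, and isomorphic to those
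of~$B$?
\item Do $B$ and $B'$ have the same inertial quotient, with the same
action?
\end{enumerate}

The algebra $B$ is known to determine the order, the rank and the
exponent of~$D$ (see \cite{kulshammer,ns}).
Bessenrodt~\cite{bessenrodt} recovered the isomorphism type of $D$ from
the modules of~$B$, provided that $D$ is already known to be abelian.
Navarro and Sambale~\cite{ns} showed that the Morita equivalence class
of $B$ determines $D$ when $|D| \le p^3$, and that for $p$-solvable $G$
the algebra $kG$ determines whether the Sylow $p$-subgroups are
abelian.  Equivalences which are defined over a complete discrete
valuation ring of characteristic zero preserve heights of characters.
For these, the defect groups of $B'$ are abelian by Brauer's height
zero conjecture \cite{km,mnst}, whose proof depends on the
classification of finite simple groups.  This argument is not
available over~$k$.  As for the second question, Puig~\cite{puig}
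showed that fusion systems are preserved by equivalences given by
bimodules with endopermutation source, and a few small $2$-groups have
been examined in the course of classifying their
blocks~\cite{eaton,ardito}.  To our knowledge, both questions have been
open in general, the second one even for Morita equivalences in
characteristic zero.

The main result of this paper, Theorem~\ref{thm:main}, gives a positive
answer to both questions.  It holds for every singular equivalence of
Morita type with level, and hence also for stable equivalences of
Morita type.  The proof does not use the classification of finite
simple groups.  As a consequence, the group algebra of an arbitrary
finite group determines whether the Sylow $p$-subgroups are abelian,
and determines them if they are (Corollary~\ref{cor:sylow}).

Our starting point is an idea of Skarts\ae{}terhagen~\cite{ska}.  In
order to transfer the finite generation condition (Fg) along a singular
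equivalence, he showed that the equivalence preserves the Hochschild
cohomology ring in high degrees, and used that (Fg) does not depend on
the low degrees.  The local rings of Hochschild cohomology away from
the origin do not depend on the low degrees either.  We show that for a
block, these local rings contain the centres of the blocks of
centralizers as retracts.  Information that seems to belong to degree
zero, and to other groups, is therefore carried along by the
equivalence.

The paper is organized as follows.

In Section~\ref{sec:blocks}, we collect what we need about blocks and
singular equivalences, including the two invariants on which the proof
rests: the order of the defect group and the Hochschild cohomology in
high degrees.

In Section~\ref{sec:local}, we describe the completion of $\HH^*(B)$ at
a maximal ideal in terms of a block $c$ of the centralizer of an
elementary abelian subgroup, and we show that $Z(c)$ is a retract of
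this completion.

In Section~\ref{sec:ci}, we show that the completion is a complete
intersection, modulo odd elements, precisely when $c$ is nilpotent with
abelian defect groups.  In that case it determines these defect groups.
This is the main ingredient in the answer to the first question.

In Section~\ref{sec:torsion}, we assume that $D$ is abelian, and show
that $\HH^*(B)$ modulo its torsion is the ring of invariants
\[
T(D,W) = (kD \tensor \Ho^*(D,k))^W .
\]

In Section~\ref{sec:invariants}, we recover $W$ and its action on $D$
from the high degrees of this ring.  The difficulty is that $W$ may
contain reflections.  We use the nilpotent elements of $T(D,W)$ to pass
to a larger representation which has none.

In Section~\ref{sec:main}, we combine these results to prove the main
theorem.

\section{Blocks and singular equivalences}
\label{sec:blocks}

In this section, we fix notation and state the known results on blocks
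and on singular equivalences that are used later.  We start with
blocks, for which our general reference is~\cite{linckelmann}.

\begin{defn}
Let $B = kGb$ be a block of $kG$.  For a $p$-subgroup $Q$ of $G$, let
$\Br_Q \colon (kG)^Q \to kC_G(Q)$ be the Brauer homomorphism.  A
\defterm{$B$-Brauer pair} is a pair $(Q,e)$, where $e$ is a block
idempotent of $kC_G(Q)$ with $\Br_Q(b)e = e$.  The $B$-Brauer pairs
form a $G$-poset whose maximal elements are conjugate.  If $(D,e_D)$ is
maximal, then $D$ is a \defterm{defect group} of $B$, and for each
$Q \le D$ there is a unique pair $(Q,e_Q) \le (D,e_D)$.  If $D$ is
abelian, then the subgroup $W = N_G(D,e_D)/C_G(D)$ of $\Aut(D)$ is the
\defterm{inertial quotient} of~$B$.
\end{defn}

The following facts are standard; part~(4) is due to Brou\'e and
Puig~\cite{broue-puig}.

\begin{prop}\cite[Chapters 6 and 8]{linckelmann}
\label{prop:blocks}
Let $B$ be a block of $kG$ with maximal Brauer pair $(D,e_D)$.
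\begin{enumerate}
\item The largest elementary divisor of the Cartan matrix of $B$ is
$|D|$.
\item If $(Q,e)$ is a $B$-Brauer pair, then $Q$ and the defect groups
of $kC_G(Q)e$ are conjugate in $G$ to subgroups of~$D$.
\item If $D$ is abelian, then $W$ is a $p'$-group, and the fusion
system of $B$ is that of $D \rtimes W$.  For $Q \le D$, the block
$kC_G(Q)e_Q$ has maximal Brauer pair $(D,e_D)$ and inertial quotient
$C_W(Q)$, and $N_G(Q,e_Q) \subseteq C_G(Q)N_G(D,e_D)$.
\item If $D$ is abelian and $W = 1$, then $B$ is a full matrix algebra
over~$kD$.
\end{enumerate}
\end{prop}

A block with abelian defect groups is \defterm{nilpotent} precisely
when $W=1$.  We write $\Omega(D)$ for the subgroup of elements of order
dividing $p$ in an abelian $p$-group~$D$.  If $W$ is any $p'$-subgroup
of $\Aut(D)$, then there is a $W$-stable decomposition
\begin{equation}
\label{eq:homocyclic}
D = D_1 \times D_2 \times \cdots \times D_n ,
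\end{equation}
where $D_j$ is a possibly trivial product of cyclic groups of
order~$p^j$, and $W$ acts faithfully on both $\Omega(D)$ and $D/D^p$
\cite[Sections 5.1 and 5.2]{gorenstein}.

We now turn to the equivalences, which were introduced by
Wang~\cite{wang}.

\begin{defn}
Two finite-dimensional algebras $\Lambda$ and $\Sigma$ are
\defterm{singularly equivalent of Morita type with level} if there are
an integer $l \ge 0$ and finite-dimensional bimodules
${}_\Lambda M_\Sigma$ and ${}_\Sigma N_\Lambda$, each projective on
both sides, such that $M \tensor_\Sigma N$ and $N \tensor_\Lambda M$
are stably isomorphic, as bimodules, to the $l$-th syzygies of
$\Lambda$ and~$\Sigma$, respectively.
\end{defn}

The functor $N \tensor_\Lambda -$ is then a triangle equivalence
between the singularity categories~\cite{wang}.  Morita equivalences
and stable equivalences of Morita type are examples with $l=0$.  A
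derived equivalence between selfinjective algebras gives a stable
equivalence of Morita type~\cite{rickard}.

\begin{lem}
\label{lem:order}
If two blocks are singularly equivalent of Morita type with level, then
their defect groups have the same order.
\end{lem}
\begin{proof}
The Grothendieck group of the singularity category of a block is the
cokernel of its Cartan matrix.  By Proposition~\ref{prop:blocks}~(1),
the exponent of this group is the order of a defect group.
\end{proof}

For a graded algebra $H$, we write $H^{>d}$ for the sum of its
components of degree greater than $d$, viewed as a graded algebra
without identity.  The next theorem applies to blocks, since these are
symmetric algebras.  For stable equivalences of Morita type between
selfinjective algebras, it goes back to
Pogorza\l{}y~\cite{pogorzaly}.

\begin{thm}\cite[Theorem~6.3]{ska}
\label{thm:ska}
If two finite-dimensional Gorenstein algebras $\Lambda$ and $\Sigma$
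are singularly equivalent of Morita type with level, then
$\HH^{>d}(\Lambda) \iso \HH^{>d}(\Sigma)$ for some $d \ge 0$.
\end{thm}

Let $H$ be a finitely generated graded-commutative algebra.  We let
$H^\bullet$ be the even part of $H$ if $p$ is odd, and all of $H$ if
$p=2$.  The prime ideals of $H$ correspond bijectively to those of the
central subalgebra $H^\bullet$, and we form localizations and
completions over $H^\bullet$.  Prime ideals need not be homogeneous,
but for odd $p$ the localizations and completions are still graded by
parity.  If $A$ is one of them, then we let $A^\flat$ be the quotient
of $A$ by the ideal generated by the odd elements when $p$ is odd, and
we put $A^\flat = A$ when $p=2$.  Thus $A^\flat$ is commutative.

We end the section with the observation that lets us use
Theorem~\ref{thm:ska} locally.

\begin{lem}
\label{lem:high-degree}
Let $H$ and $H'$ be finitely generated graded-commutative algebras.  An
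isomorphism $\psi \colon H^{>d} \to H'^{>d}$ induces an order
preserving bijection $\p \mapsto \p'$ between the prime ideals not
containing $H^{>0}$ and those not containing $H'^{>0}$.  It also
induces isomorphisms $H_\p \iso H'_{\p'}$ which are compatible with
$\psi$ and with each other, and which preserve parity if $p$ is odd.
\end{lem}
\begin{proof}
Let $f$ be homogeneous of even degree greater than~$d$.  Every element
of $H[f^{-1}]$ can be written as $a/f^n$ with $a \in H^{>d}$, and such
a fraction is zero if and only if some power of $f$ annihilates~$a$.
Hence $a/f^n \mapsto \psi(a)/\psi(f)^n$ is an isomorphism of graded
algebras $H[f^{-1}] \to H'[\psi(f)^{-1}]$.  These isomorphisms are
compatible as $f$ varies, and every prime ideal not containing $H^{>0}$
avoids some such~$f$.
\end{proof}

\section{Local rings of Hochschild cohomology}
\label{sec:local}

In this section, we describe the completions of the Hochschild
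cohomology ring of a block at its maximal ideals.  The maximal ideals
themselves are known from work of Pakianathan and Witherspoon~\cite{pw}
and Linckelmann~\cite{linckelmann-varieties}, and the passage to
centralizers is a familiar technique in group cohomology; compare
\cite{quillen,benson-principal}.  We need the local rings together with
their nilpotent elements, so we give the proofs.

We write $\Ho^*(G) = \Ho^*(G,k)$, and we let $V_G$ be the variety of
maximal ideals of $\Ho^\bullet(G)$.  By the Evens--Venkov theorem,
$\Ho^*(K,M)$ is a finitely generated module over the Noetherian ring
$\Ho^\bullet(G)$ for every subgroup $K$ of $G$ and every
finite-dimensional $kK$-module~$M$.  We denote its completion at a
point $w \in V_G$ by $\Ho^*(K,M)^\wedge_w$.  This is the direct sum of
its completions at the finitely many points of $V_K$ lying over~$w$.
Restriction and transfer are $\Ho^\bullet(G)$-linear, so they extend to
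the completions.

Letting $G$ act on $kG$ by conjugation, we identify the graded algebras
$\HH^*(kG)$ and $\Ho^*(G,kG)$, as in~\cite{sw}.  For a block $B$, this
gives $\HH^*(B) = \Ho^*(G,B)$.

If $E$ is an elementary abelian $p$-subgroup of $G$, then we let
$V_E^+$ be the set of points of $V_E$ which do not come from a proper
subgroup of~$E$.  It is the complement of finitely many hyperplanes.
For $v \in V_E$ and $E \le K \le G$, we write $v_K$ for the image of
$v$ in~$V_K$.  We use Quillen's stratification theorem in the following
form; see also \cite[Section~5.6]{benson}.

\begin{thm}\cite{quillen}
\label{thm:quillen}
Every point of $V_G$ has the form $v_G$ for an elementary abelian
$p$-subgroup $E$ and a point $v \in V_E^+$.  The pair $(E,v)$ is unique
up to conjugation in $G$, and its stabilizer in $G$ is $C_G(E)$.
\end{thm}

For the next three lemmas, fix such a pair $(E,v)$, and let
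$L = C_G(E)$.  Since $E$ is central in $L$, the theorem has the
following consequence for a subgroup $K$ of~$L$.  If $E \le K$, then
$v_K$ is the only point of $V_K$ over $v_L$, and otherwise there is no
such point.

\begin{lem}
\label{lem:restriction}
For every finite-dimensional $kG$-module $M$, restriction induces an
isomorphism
\[
\Ho^*(G,M)^\wedge_{v_G} \to \Ho^*(L,M)^\wedge_{v_L}.
\]
\end{lem}
\begin{proof}
Let $\varepsilon$ be the idempotent of $\Ho^\bullet(L)^\wedge_{v_G}$
which belongs to the point~$v_L$.  The map in question is
$y \mapsto \varepsilon \res(y)$.  Let
$x \in \varepsilon\Ho^*(L,M)^\wedge_{v_G}$.  By the Mackey formula and
the projection formula,
\[
\varepsilon \res^G_L \tr_L^G(x)
= \sum_{g \in L \backslash G/L}
\tr_{L \cap \cj{g}{L}}^{L}
\bigl( \res(\varepsilon) \res(\cj{g}{\varepsilon}) \res(\cj{g}{x}) \bigr).
\]
The term indexed by $g$ is zero unless some point of
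$V_{L \cap \cj{g}{L}}$ lies over both $v_L$ and $\cj{g}{(v_L)}$.  A
pair representing such a point is conjugate to $(E,v)$ in $L$, and
therefore equal to $(E,v)$.  For the same reason it is equal to
$\cj{g}{(E,v)}$.  By Theorem~\ref{thm:quillen}, this forces $g \in L$.
Thus $\varepsilon \res \tr(x) = x$, and our map is surjective.

Taking $M=k$ and $x=\varepsilon$, we see that $\tr(\varepsilon)$ is a
unit in the local ring $\Ho^\bullet(G)^\wedge_{v_G}$.  Since
$\tr(\varepsilon \res(y)) = \tr(\varepsilon)y$, the map is also
injective.
\end{proof}

We define a linear map
\[
\rho_L \colon \HH^*(kG) = \Ho^*(G,kG) \to \Ho^*(L,kL) = \HH^*(kL)
\]
by restricting to $L$ and then applying the projection $kG \to kL$
along $k[G \setminus L]$.  It agrees with $\Br_E$ in degree zero, and
its image consists of $N_G(E)$-invariant elements.  It need not be
multiplicative, but it becomes so after completion.

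\begin{lem}
\label{lem:brauer}
The map $\rho_L$ induces an isomorphism of algebras
\[
\HH^*(kG)^\wedge_{v_G} \to \HH^*(kL)^\wedge_{v_L}.
\]
\end{lem}
\begin{proof}
By Shapiro's lemma, $\Ho^*(L,k[G \setminus L])$ is a direct sum of
modules $\Ho^*(C_L(g))$ with $g \notin L$.  None of the groups $C_L(g)$
contains $E$, so the completion of this sum at $v_L$ is zero.  The
inclusion $kL \to kG$ therefore induces an isomorphism of algebras
$\Ho^*(L,kL)^\wedge_{v_L} \to \Ho^*(L,kG)^\wedge_{v_L}$, whose inverse
is induced by the projection.  Now apply Lemma~\ref{lem:restriction}
with $M = kG$.
\end{proof}

For a block idempotent $e$ of $kL$, we put
\[
A(E,v,e) = \HH^*(kLe)^\wedge_{v_L}.
\]
The retraction in the following lemma is what connects high degrees
with degree zero.

\begin{lem}
\label{lem:retract}
Let $c = kLe$.  The algebra $A = A(E,v,e)$ is local, and the natural
map $Z(c) \to A^\flat$ has a left inverse which is a homomorphism of
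algebras.
\end{lem}
\begin{proof}
The group $E$ acts trivially on $c$, and $L$ acts trivially on
$\Ho^*(E)$.  Hence restriction to $E$ is an algebra homomorphism
\[
\HH^*(c) \to (\Ho^*(E) \tensor c)^L = \Ho^*(E) \tensor Z(c).
\]
Evaluating the first factor at $v$, we get an algebra homomorphism
$\HH^*(c) \to Z(c)$.  It is the identity in degree zero, it annihilates
the maximal ideal $v_L$ of $\Ho^\bullet(L)$, and for odd $p$ it
annihilates the odd elements.  It therefore induces a homomorphism
$\theta \colon A \to Z(c)$ which factors through $A^\flat$ and gives
the required left inverse.

Since $A$ is finite over a complete local ring, it remains to show that
it has no nontrivial idempotents.  As $Z(c)$ is local, it suffices to
show that an idempotent $\varepsilon$ with $\theta(\varepsilon) = 0$ is
zero.  Choose subgroups $E = Q_0 < Q_1 < \cdots < Q_n$, each of index
$p$ in the next, such that $Q_n$ is a Sylow $p$-subgroup of~$L$.  Let
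$\varepsilon_i$ be the restriction of $\varepsilon$ to
$\Ho^*(Q_i,c)^\wedge_{v_L}$.  The idempotent $\varepsilon_0$ lies in
the kernel of the evaluation map $\Ho^*(E)^\wedge_v \tensor c \to c$.
This kernel is contained in the Jacobson radical, so
$\varepsilon_0 = 0$.

Assume that $\varepsilon_{i-1} = 0$, and let $\beta \in \Ho^2(Q_i)$ be
the inflation of a generator of $\Ho^2(Q_i/Q_{i-1})$.  The
Quillen--Venkov lemma (\cite{qv}; see \cite[Section~5.2]{benson}) says
that a product of two elements of $\Ho^*(Q_i,c)$ which restrict to zero
on $Q_{i-1}$ is a multiple of~$\beta$.  Completion is exact, so the
same holds after completion, and $\varepsilon_i = \varepsilon_i^2$ is a
multiple of~$\beta$.  But $\beta$ restricts to zero on $E$, so it
vanishes at the only point of $V_{Q_i}$ over~$v_L$.  Thus
$\varepsilon_i$ lies in the Jacobson radical, and $\varepsilon_i = 0$.
By induction $\varepsilon_n = 0$.  Restriction to a Sylow $p$-subgroup
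is injective, so $\varepsilon = 0$.
\end{proof}

We can now describe all the complete local rings.

\begin{prop}
\label{prop:local}
Let $B = kGb$ be a block.
\begin{enumerate}
\item For every pair $(E,v)$ with $v \in V_E^+$, the map $\rho_L$
induces an isomorphism
\[
\HH^*(B)^\wedge_{v_G} \iso \prod_e A(E,v,e),
\]
where $e$ runs through the idempotents such that $(E,e)$ is a
$B$-Brauer pair.
\item The completions of $\HH^*(B)$ at its maximal ideals are precisely
the algebras $A(E,v,e)$ which occur in~\textup{(1)}.  If $E \ne 1$,
then the corresponding maximal ideal does not contain $\HH^{>0}(B)$.
\end{enumerate}
\end{prop}
\begin{proof}
The isomorphism of Lemma~\ref{lem:brauer} takes $b$ to $\Br_E(b)$,
which gives~(1).  The algebra $\HH^*(B)^\wedge_{v_G}$ is the product of
the completions of $\HH^*(B)$ at the maximal ideals over $v_G$, and the
factors in~(1) are local by Lemma~\ref{lem:retract}.  Together with
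Theorem~\ref{thm:quillen}, this gives the first statement in~(2).  If
$E \ne 1$, then $v_G$ is not the origin of $V_G$, which gives the
second.
\end{proof}

\section{Complete intersections and nilpotent blocks}
\label{sec:ci}

We now determine when the local rings of the previous section are
complete intersections.  The retraction reduces this to a question
about centres of blocks, which is answered by a theorem of Okuyama and
Tsushima.

\begin{thm}\cite{ot}
\label{thm:ot}
If all ordinary irreducible characters in a block have the same degree,
then the block has abelian defect groups and trivial inertial quotient.
\end{thm}

We need the following known form of this result; see \cite{muller,ot}.
We include the short reduction.

\begin{lem}
\label{lem:centre}
If the centre of a block $c$ is a Gorenstein ring, then $c$ is
nilpotent with abelian defect groups.
\end{lem}
\begin{proof}
Let $\Lambda$ be the basic algebra of $c$, and let
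$Z = Z(\Lambda) \iso Z(c)$.  Since $\Lambda$ is basic and symmetric,
its socle is central, and its dimension is the number of simple
modules.  We have $\soc \Lambda \subseteq \soc Z$, and $\soc Z$ is
one-dimensional.  Hence $\Lambda$ is local and
$\soc \Lambda = \soc Z$.  A symmetrizing form on $\Lambda$ does not
vanish on the socle, so it is nondegenerate on~$Z$.  The orthogonal
complement of $Z$ is $[\Lambda,\Lambda]$, and therefore
$\Lambda = Z \oplus [\Lambda,\Lambda]$.  As
$[\Lambda,\Lambda] \subseteq \rad^2 \Lambda$, the subalgebra $Z$
generates $\Lambda$, so $\Lambda = Z$.

Thus $c$ has one simple module, and its Cartan invariant is $\dim Z$,
the number of irreducible characters in~$c$.  The Cartan invariant is
also the sum of the squares of the decomposition numbers.  These are
therefore all equal to~$1$, and Theorem~\ref{thm:ot} applies.
\end{proof}

\begin{prop}
\label{prop:ci}
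Let $A = A(E,v,e)$ and $c = kC_G(E)e$.  Then $A^\flat$ is a complete
intersection if and only if $c$ is nilpotent with abelian defect
groups.  In this case, the algebra $A^\flat$ determines the defect
groups of $c$ up to isomorphism.
\end{prop}
\begin{proof}
A commutative Noetherian local ring is a complete intersection if and
only if the Betti numbers of its residue field grow at most
polynomially (\cite{gulliksen}; see \cite[Theorem~8.1.2]{avramov}).  By
Lemma~\ref{lem:retract}, the graded vector space $\Tor^{Z(c)}(k,k)$ is
a direct summand of $\Tor^{A^\flat}(k,k)$.  Hence, if $A^\flat$ is a
complete intersection, then so is $Z(c)$.  Then $Z(c)$ is Gorenstein,
and Lemma~\ref{lem:centre} applies.

Conversely, assume that $c$ is nilpotent with an abelian defect group
$C$ of rank~$r$.  By Proposition~\ref{prop:blocks}~(4), we have
$\HH^*(c) \iso kC \tensor \Ho^*(C)$.  The algebra $\Ho^*(C)$ is the
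tensor product of a polynomial algebra in $r$ variables and an exterior
algebra on generators of degree one.  If $p=2$, then the number $s$ of
exterior generators is the rank of the subgroup $C^2$ of squares.  If
$p$ is odd, then the exterior generators disappear in $A^\flat$, and we
put $s=0$.  In both cases, completing at any maximal ideal gives
\[
A^\flat \iso k[[t_1,\ldots,t_r]] \tensor kC \tensor
k[x_1,\ldots,x_s]/(x_1^2,\ldots,x_s^2),
\]
which is a complete intersection of Krull dimension~$r$.

Let $\m$ be its maximal ideal.  For a power $q>1$ of $p$, let
$\m^{[q]}$ be the ideal generated by the $q$-th powers of the elements
of~$\m$.  Then
\[
\dim_k A^\flat/\m^{[q]} = q^r \cdot |C/C^q| \cdot 2^s .
\]
For $p=q=2$ this number is $2^{2r+s}$, so $A^\flat$ determines~$s$.  It
then determines all the numbers $|C/C^q|$, and these determine~$C$.
\end{proof}

\section{Hochschild cohomology modulo torsion}
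\label{sec:torsion}

To find the inertial quotient, we have to know how the local rings fit
together.  In this section, we compute a quotient of the whole
Hochschild cohomology ring of a block with abelian defect groups.

\begin{defn}
Let $H$ be a finitely generated graded-commutative algebra of Krull
dimension~$r$.  The \defterm{torsion ideal} $\tau(H)$ consists of the
elements whose support has dimension less than~$r$.  Equivalently,
these are the elements which vanish in $H_\p$ for every prime ideal
$\p$ with $\dim H/\p = r$.
\end{defn}

Throughout the section, $B=kGb$ is a block with maximal Brauer pair
$(D,e_D)$, where $D$ is abelian of rank $r \ge 1$, and $W$ is the
inertial quotient.  We put
\[
E = \Omega(D), \qquad L = C_G(E), \qquad e = e_E, \qquad c = kLe,
\qquad N = N_G(D,e_D).
\]
Since $W$ acts faithfully on $E$, Proposition~\ref{prop:blocks} shows
that $c$ is a matrix algebra over $kD$, that $L \cap N = C_G(D)$, and
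that $N_G(E,e) = LN$.  In particular $N_G(E,e)/L \iso W$, and this
group acts on $\HH^*(c)$.  We first identify the action.

\begin{lem}
\label{lem:equivariant}
There is a $W$-equivariant isomorphism of graded algebras
\[
\HH^*(c) \iso kD \tensor \Ho^*(D).
\]
\end{lem}
\begin{proof}
Let $C = C_G(D)$.  The block $kCe_D$ is a matrix algebra over $kD$, and
it is free as a module over its central subalgebra $kDe_D$.  By
comparing dimensions, its centre is $kDe_D \iso kD$.  Consider the
$N$-equivariant algebra homomorphism
\[
Z(c) \to Z(kCe_D), \qquad z \mapsto \Br_D(z)e_D .
\]
Since $D$ is a defect group of $kCe_D$, every element of $Z(kCe_D)$ is
a relative trace $\tr_D^C(y)$ with $y \in kCe_D$.  We have
\[
\Br_D(e \tr_D^L(y))e_D = \tr_D^{N_L(D)}(y)e_D = \tr_D^{L \cap N}(y)
= \tr_D^C(y).
\]
The homomorphism is therefore surjective.  Both sides have dimension
$|D|$, so we get an $N$-equivariant isomorphism $Z(c) \iso kD$.

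Write $c$ as a matrix algebra over the local ring $Z(c)$.  By the
Skolem--Noether theorem, any automorphism of $c$ differs by an inner
automorphism from the one given by its action on the matrix entries.
Inner automorphisms act trivially on Hochschild cohomology.  Hence the
isomorphisms
$\HH^*(c) \iso \HH^*(Z(c)) \iso \HH^*(kD) = kD \tensor \Ho^*(D)$ are
$N$-equivariant.
\end{proof}

By Proposition~\ref{prop:local}~(1) and
Proposition~\ref{prop:blocks}~(2), the support of $\HH^*(B)$ in $V_G$
is contained in the image of~$V_E$.  In the same way, the support of
$\HH^*(c)$ in $V_L$ is contained in the image of~$V_E$.  This allows us
to check equations in $\HH^*(c)$ at the points of~$V_E^+$.

\begin{lem}
\label{lem:pure}
The support of a nonzero element of $\HH^*(c)$ has dimension~$r$.  In
particular, an element which vanishes in $A(E,v,e)$ for all
$v \in V_E^+$ is zero.
\end{lem}
\begin{proof}
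By Lemma~\ref{lem:equivariant}, the algebra $\HH^*(c)$ is free of
finite rank over a central polynomial subalgebra in $r$ variables.
This gives the first statement.  The dimension of a support may also be
computed in $V_L$, since $\HH^*(c)$ is finite over $\Ho^\bullet(L)$.
An element as in the second statement is supported on the image of
$V_E \setminus V_E^+$, which has dimension less than~$r$.
\end{proof}

We can now prove the main result of the section.  Recall that
$T(D,W)$ denotes the graded algebra $(kD \tensor \Ho^*(D))^W$.

\begin{prop}
\label{prop:torsion}
The algebra $\HH^*(B)$ has Krull dimension $r$, and there is an
isomorphism of graded algebras
\[
\HH^*(B)/\tau(\HH^*(B)) \iso T(D,W).
\]
\end{prop}
\begin{proof}
Define $\rho \colon \HH^*(B) \to \HH^*(c)^W$ by
$\rho(a) = e\rho_L(a)$.  This map preserves degrees and takes $b$
to~$e$.  For every $v \in V_E^+$, its composition with the map to
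$A(E,v,e)$ is multiplicative by Lemma~\ref{lem:brauer}.  Hence $\rho$
is an algebra homomorphism by Lemma~\ref{lem:pure}.

We show that $\rho$ is surjective.  Let $y \in \HH^*(c)^W$, and view
$y$ as an element of $\Ho^*(L,kG)$.  The Mackey formula gives
\[
\res^G_L \tr_L^G(y) = \sum_{g \in L \backslash G/L}
\tr_{L \cap \cj{g}{L}}^L \res(\cj{g}{y}).
\]
Let $v \in V_E^+$, and suppose that the term indexed by $g$ is nonzero
in the completion at~$v_L$.  Then $E \le L \cap \cj{g}{L}$, and the
image of $v$ in $V_{\cj{g}{L}}$ lies in the support of $\cj{g}{y}$.
This support is contained in the image of $V_{\cj{g}{E}}$.  By
Theorem~\ref{thm:quillen}, the group $E$ is conjugate in $\cj{g}{L}$ to
a subgroup of the central subgroup $\cj{g}{E}$, so $g \in N_G(E)$.  For
such $g$, the term is $\cj{g}{y}$, and $e \cdot \cj{g}{y}$ is $y$ if
$g \in N_G(E,e)$ and zero otherwise.  Using Lemma~\ref{lem:brauer}, we
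conclude that $\rho(b\tr_L^G(y))$ and $|W|y$ have the same image in
$A(E,v,e)$.  They are then equal by Lemma~\ref{lem:pure}.  As $|W|$ is
prime to $p$, the map $\rho$ is surjective.  Together with the bound on
the support, this shows that $\HH^*(B)$ has Krull dimension~$r$.

It remains to find the kernel.  The map $\rho$ is
$\Ho^\bullet(G)$-linear, so it annihilates the torsion ideal by
Lemma~\ref{lem:pure}.  Conversely, assume that $\rho(a)=0$.  Any
$B$-Brauer pair $(E,e_1)$ is contained in a conjugate
$\cj{g}{(D,e_D)}$.  Then $\cj{g}{E} = E$ by comparing ranks, and so
$e_1 = \cj{g}{e}$.  Since $\rho_L(a)$ is $N_G(E)$-invariant, we get
$e_1\rho_L(a)=0$ for all such~$e_1$.  By
Proposition~\ref{prop:local}~(1), the element $a$ vanishes in the
completion at $v_G$ for every $v \in V_E^+$.  Its support thus has
dimension less than~$r$.  The result now follows from
Lemma~\ref{lem:equivariant}.
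\end{proof}

\section{Recovering a group from its invariants}
\label{sec:invariants}

This section does not involve blocks.  We let $D$ be a nontrivial
abelian $p$-group of rank $r$ and $W$ a $p'$-subgroup of $\Aut(D)$, and
we show that the high degrees of $T(D,W)$ determine $W$ up to
conjugacy.

It is not enough to work modulo nilpotent elements.  For instance, if
$p \equiv 1 \pmod 4$, then $\GL_2(\Fp)$ contains both $C_2 \times C_4$
and the dihedral group of order $8$ as reflection groups, and each has
a polynomial ring of invariants with generators of degrees $2$
and~$4$.  Without reflections this cannot happen, by the following
version of a theorem of Prill~\cite{prill}.

\begin{lem}
\label{lem:cover}
Let $X$ and $X'$ be finite-dimensional vector spaces, and let
$\Gamma \le \GL(X)$ and $\Gamma' \le \GL(X')$ be $p'$-groups in which
no nonidentity element fixes a hyperplane pointwise.  Then every
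algebra isomorphism $k[X]^\Gamma \to k[X']^{\Gamma'}$ extends to an
isomorphism $k[X] \to k[X']$ which conjugates $\Gamma$ onto~$\Gamma'$.
\end{lem}
\begin{proof}
Identify the two rings of invariants, and embed the fields $k(X)$ and
$k(X')$ in a separable closure of the common field of invariants.  They
are Galois extensions with groups $\Gamma$ and $\Gamma'$, and by the
hypothesis they are unramified at all primes of height one.  Their
compositum is therefore a Galois extension of $k(X)$, of degree prime
to $p$, which is unramified at all height one primes of $k[X]$.  By
purity of the branch locus \cite[X.3.1]{sga1}, it defines a connected
\'etale Galois cover of~$X$.  An affine space has no nontrivial such
cover of degree prime to~$p$ \cite[XIII.2.12 and XIII.4.6]{sga1}.
Hence $k(X') \subseteq k(X)$, and equality holds by symmetry.  Both
$k[X]$ and $k[X']$ are the integral closure of the ring of invariants
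in this field, and both $\Gamma$ and $\Gamma'$ are its Galois group.
\end{proof}

We now introduce the representation to which the lemma will be applied.
Choose a decomposition as in~\eqref{eq:homocyclic}, and put
$X_j = (D_j/D_j^p) \tensor_{\Fp} k$ and $X = \bigoplus_j X_j$.  If
$p^j > 2$, then $\Ho^*(D_j)$ is the tensor product of the exterior
algebra on $\Ho^1(D_j)$ and the symmetric algebra on the classes of
degree two coming from integral cohomology.  If $p^j=2$, then it is the
symmetric algebra on $\Ho^1(D_j)$.  In both cases the polynomial
generators span a $W$-module isomorphic to~$X_j^*$.  We thus have a
$W$-equivariant decomposition
\[
\Ho^*(D) = \textstyle\bigwedge(Y) \tensor S,
\qquad S \iso k[X],
\]
where $Y$ is concentrated in degree one.  We let $R = S^W$, and we let
$F$ be the fraction field of~$S$.

Put $P = kD$ if $p$ is odd, and $P = kD \tensor \bigwedge(Y)$ if $p=2$.
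In both cases,
\[
P \iso k[y_1,\ldots,y_m]/(y_1^{q_1},\ldots,y_m^{q_m}),
\]
where every $q_i>1$ is a power of~$p$.  Let $J$ be the radical of $P$,
and let $U = J/J^2$.  Then $U \iso X$ if $p$ is odd, and
$U \iso X \oplus Y$ if $p=2$.  For $j \ge 1$, let $U_j$ be the subspace
of $U$ spanned by the $y_i$ with $q_i \le p^j$.  For $q=p^j$, the
nonzero elements $y_i^q$ form a minimal set of generators of $J^{[q]}$,
so
\begin{equation}
\label{eq:frobenius}
U_j = \{\, a \in J \mid a^q \in J \cdot J^{[q]} \,\}/J^2 .
\end{equation}
The same description holds after extending scalars to~$F$.  The spaces
$U_j$ are $W$-stable, and
\begin{equation}
\label{eq:layers}
U_j/U_{j-1} \iso X_j \qquad \text{for $j \ge 2$.}
\end{equation}

Finally, let
\[
\OO = \Sym(U) \tensor S = k[U^* \times X],
\]
with the grading given by $\OO_i = \Sym^i(U) \tensor S$.  Since $W$
acts faithfully on both $U$ and~$X$, no nonidentity element of $W$
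fixes a hyperplane of $U^* \times X$ pointwise.  We have
$\Sym^i(U) = J^i/J^{i+1}$ for $i<p$, so $P$ only sees the degrees below
$p$ in~$\OO$.  The next lemma shows that these degrees are enough.

For a prime ideal $\q$ of $R$, a subscript $\q$ denotes localization as
an $R$-module.

\begin{lem}
\label{lem:integral}
Let $\q$ be a prime ideal of height one in~$R$.  Then $(\OO^W)_\q$ is
integral over its subring generated by the components $(\OO_i^W)_\q$
with $0 \le i<p$.
\end{lem}
\begin{proof}
A subgroup of $W$ which fixes a hyperplane of $X$ pointwise is embedded
in $k^\times$ by the determinant.  The representation $X$ is defined
over $\Fp$, so such a subgroup has order less than~$p$.  Hence the
points of $X$ whose stabilizer has order at least $p$ lie in a finite
union of subspaces of codimension at least two.  We can therefore
choose $h \in R \setminus \q$ which vanishes at all these points.

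Let $(\xi,x) \in U^* \times X$, with $\xi \ne 0$ and $h(x) \ne 0$, and
let $W_x$ be the stabilizer of~$x$.  Choose $u \in U$ such that
$(gu)(\xi) \ne 0$ for all $g \in W_x$.  Choose $f \in S$ with
$f(x) = 1$ which vanishes on the rest of the orbit of~$x$.  The
invariant
\[
\sum_{w \in W} w \Bigl( f \prod_{g \in W_x} gu \Bigr)
\]
has degree $|W_x| < p$, and its value at $(\xi,x)$ is
$|W_x| \prod_g (gu)(\xi) \ne 0$.

By the Nullstellensatz, $U$ lies in the radical of the ideal of
$\OO[h^{-1}]$ generated by $\OO_1^W, \ldots, \OO_{p-1}^W$.  The
quotient by this ideal is then finite over $S[h^{-1}]$, and hence over
$R[h^{-1}]$.  By induction on the degree, $\OO[h^{-1}]$ is a finite
module over the $R[h^{-1}]$-algebra generated by these components.
Localizing at $\q$ gives the result.
\end{proof}

We now come to the reconstruction of~$W$.

\begin{prop}
\label{prop:invariants}
Let $W$ and $W'$ be $p'$-subgroups of $\Aut(D)$.  If there is an
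isomorphism $\psi \colon T(D,W)^{>d} \to T(D,W')^{>d}$ of graded
algebras without identity, then $W$ and $W'$ are conjugate in
$\Aut(D)$.
\end{prop}
\begin{proof}
Write $T = T(D,W)$, and mark the objects belonging to $W'$ with a
prime.  The nilradical $\n$ of $T$ is a prime ideal, and $T$ is the
direct sum of $\n$ and the subalgebra~$R$.

Assume first that $r=1$.  If $p=2$, then $W = W' = 1$.  If $p$ is odd,
then $R$ is a polynomial ring on one generator of degree $2|W|$.  Thus
$\psi$ gives $|W| = |W'|$, and $W=W'$ since $\Aut(D)$ is cyclic.  From
now on we assume that $r \ge 2$.  Then no prime ideal of height at most
one contains $T^{>0}$, so Lemma~\ref{lem:high-degree} applies to all of
them.

We first show that $\psi$ induces an isomorphism
$\OO^W \to \OO'^{W'}$.  We use Galois descent for the extension
$F/F^W$: a vector space over $F$ with a semilinear action of $W$ is
obtained from its invariants by extension of scalars.  We have
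$T_\n = (kD \tensor \bigwedge(Y) \tensor F)^W$, and by descent
\[
T_\n^\flat = (P \tensor F)^W .
\]
This is a local ring with residue field $F^W$.  If $\M$ is its maximal
ideal, then $\M^i = (J^i \tensor F)^W$ for all~$i$.  Hence the
symmetric algebra of $\M/\M^2$ over the residue field is
\[
\mathscr{S} = (\Sym(U) \tensor F)^W ,
\]
and the multiplication map $\mathscr{S}_i \to \M^i/\M^{i+1}$ is
bijective for $i<p$.

Let $\q$ be a prime of height one.  Taking $W$-invariants is exact, so
the image of $T_\q$ in $T_\n^\flat$ is $(P \tensor S_\q)^W$.  For
$i<p$, intersect this image with $\M^i$ and map the intersection to
$\M^i/\M^{i+1} = \mathscr{S}_i$.  The result is $(\OO_i^W)_\q$.  The
ring $(\OO^W)_\q$ is normal, so by Lemma~\ref{lem:integral} it is the
integral closure in $\mathscr{S}$ of the subring generated by these
subspaces.  Moreover, $S$ is the intersection of the rings $S_\q$, and
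so $\OO^W$ is the intersection of the rings $(\OO^W)_\q$.  We have thus
constructed $\OO^W$ from $T_\n$ and the maps $T_\q \to T_\n$ alone.  By
Lemma~\ref{lem:high-degree}, the map $\psi$ induces an isomorphism
$\OO^W \to \OO'^{W'}$ which preserves the components~$\OO_i^W$.  Its
restriction $R \to R'$ takes the ideal $R^{>0}$ of elements of positive
cohomological degree to $R'^{>0}$, since $R^{>0}$ is the radical of
$R^{>d}$.

By Lemma~\ref{lem:cover}, this isomorphism extends to an isomorphism
$\varphi \colon \OO \to \OO'$ which conjugates $W$ onto~$W'$.  We use
it to identify the abstract groups $W$ and~$W'$, and we compare their
representations.

The subring $S$ is the integral closure of $R$ in $\OO$, and $S^{>0}$
is the radical of $R^{>0}S$.  Hence $\varphi$ takes $S$ to $S'$ and
$S^{>0}$ to $S'^{>0}$.  Since $S^{>0}/(S^{>0})^2 \iso X^*$, we get an
isomorphism of $W$-modules $X \iso X'$.

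The ideal $I = U\OO$ is the radical of the ideal generated by the
components $\OO_i^W$ with $i>0$.  Thus $\varphi(I) = I'$, and $\varphi$
induces an equivariant semilinear isomorphism
\[
\bar\varphi \colon U \tensor S = I/I^2 \to I'/I'^2 = U' \tensor S' .
\]
After passing to fraction fields, $\bar\varphi$ is the extension of
scalars of the isomorphism $\M/\M^2 \to \M'/\M'^2$ induced by~$\psi$.
By \eqref{eq:frobenius} and descent, we have
\[
(U_j \tensor F)^W = \{\, a \in \M \mid a^q \in \M \cdot \M^{[q]} \,\}/\M^2
\qquad \text{for $q = p^j$.}
\]
Therefore $\bar\varphi$ takes $U_j \tensor F$ to $U'_j \tensor F'$, and
hence $U_j \tensor S$ to $U'_j \tensor S'$.  Reducing modulo $S^{>0}$,
we get an isomorphism of $W$-modules $U \to U'$ which takes each $U_j$
to~$U'_j$.

By~\eqref{eq:layers}, we have $X_j \iso X'_j$ for all $j \ge 2$.  Since
$X \iso X'$, we also have $X_1 \iso X'_1$.  By the Noether--Deuring
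theorem, $D_j/D_j^p$ and $D'_j/D_j'^p$ are isomorphic $\Fp W$-modules.
As $|W|$ is prime to $p$, the groups $D_j$ and $D'_j$ are projective
modules over $(\mathbb{Z}/p^j)W$, so this isomorphism lifts to an
isomorphism $D_j \iso D'_j$.  The product of these maps is an
automorphism of $D$ which conjugates $W$ onto~$W'$.
\end{proof}

\section{Defect groups and fusion systems}
\label{sec:main}

We have now assembled everything needed for the main theorem.  The
local results of Sections \ref{sec:local} and~\ref{sec:ci} identify the
defect group, and the global results of Sections \ref{sec:torsion}
and~\ref{sec:invariants} identify the inertial quotient.

\begin{thm}
\label{thm:main}
Let $B$ and $B'$ be blocks of $kG$ and $kG'$, with defect groups $D$
and~$D'$.  Assume that $B$ and $B'$ are singularly equivalent of Morita
type with level, and that $D$ is abelian.  Then there is an isomorphism
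$D \to D'$ which carries the inertial quotient of $B$ onto that
of~$B'$.  In particular, the fusion systems of $B$ and $B'$ are
isomorphic.
\end{thm}
\begin{proof}
We have $|D| = |D'|$ by Lemma~\ref{lem:order}, so we may assume that
$D \ne 1$.  By Theorem~\ref{thm:ska}, there is an isomorphism
$\psi \colon \HH^{>d}(B) \to \HH^{>d}(B')$ for some~$d$.

Let $E = \Omega(D)$ and $e = e_E$, and choose $v \in V_E^+$.  The block
$kC_G(E)e$ is nilpotent with defect group $D$, by
Proposition~\ref{prop:blocks}~(3).  By Proposition~\ref{prop:local},
the algebra $A(E,v,e)$ is the completion of $\HH^*(B)$ at a maximal
ideal which does not contain $\HH^{>0}(B)$.
Lemma~\ref{lem:high-degree} gives a maximal ideal of $\HH^*(B')$ with
an isomorphic completion.  Applying Proposition~\ref{prop:local} to
$B'$, we find a $B'$-Brauer pair $(E',e')$ and a point
$v' \in V_{E'}^+$ such that
\[
A(E,v,e)^\flat \iso A(E',v',e')^\flat .
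\]
By Proposition~\ref{prop:ci}, the left side is a complete intersection.
The same proposition then shows that $kC_{G'}(E')e'$ is nilpotent with
abelian defect groups, and that these are isomorphic to~$D$.  By
Proposition~\ref{prop:blocks}~(2), they are conjugate to subgroups
of~$D'$.  Since $|D| = |D'|$, we conclude that $D \iso D'$.

Identify $D'$ with $D$, and let $W$ and $W'$ be the two inertial
quotients.  By Proposition~\ref{prop:torsion}, both Hochschild
cohomology rings have Krull dimension $r \ge 1$, where $r$ is the rank
of~$D$.  The prime ideals of dimension $r$ do not contain the elements
of positive degree, and they are characterized by the transcendence
degree of their residue fields.  By Lemma~\ref{lem:high-degree}, the
map $\psi$ therefore matches the torsion ideals in degrees greater
than~$d$.  Proposition~\ref{prop:torsion} now gives
$T(D,W)^{>d} \iso T(D,W')^{>d}$, and $W$ and $W'$ are conjugate in
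$\Aut(D)$ by Proposition~\ref{prop:invariants}.  The statement about
fusion systems follows from Proposition~\ref{prop:blocks}~(3).
\end{proof}

The hypothesis that one of the defect groups is abelian cannot be
omitted, even for isomorphic blocks.

\begin{ex}
Garc\'ia-Lucas, Margolis and del R\'io~\cite{gmr} found nonisomorphic
groups $Q$ and $Q'$ of order $2^9$ such that $kQ \iso kQ'$ for every
field $k$ of characteristic~$2$.  The algebras $kQ$ and $kQ'$ are
blocks, and their defect groups are $Q$ and~$Q'$.
\end{ex}

Specializing the theorem answers the two questions from the
introduction.

\begin{cor}
\label{cor:morita}
Let $B$ be a block with abelian defect groups.  Every block which is
Morita equivalent, derived equivalent or stably equivalent of Morita
type to $B$ has the same defect groups and the same fusion system as
$B$, up to isomorphism.
\end{cor}
\begin{proof}
As explained in Section~\ref{sec:blocks}, each of these equivalences
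gives a singular equivalence of Morita type with level.
\end{proof}

The corollary also holds for equivalences over a complete discrete
valuation ring with residue field $k$, since these reduce to
equivalences over~$k$.  We end with a consequence for whole group
algebras.

\begin{cor}
\label{cor:sylow}
Let $K$ be any field of characteristic $p$, and let $G$ and $G'$ be
finite groups such that $KG$ and $KG'$ are Morita equivalent
$K$-algebras.  If the Sylow $p$-subgroups of $G$ are abelian, then they
are isomorphic to those of~$G'$.
\end{cor}
\begin{proof}
After extending scalars, we may assume that $K$ is algebraically
closed.  The equivalence matches the blocks of the two group algebras,
and it preserves the orders of their defect groups by
Lemma~\ref{lem:order}.  The Sylow $p$-subgroups are the defect groups
of the principal block, and no block has larger defect groups.  Hence
the principal block of $KG$ corresponds to a block of $KG'$ whose
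defect groups are Sylow $p$-subgroups of~$G'$.  The result follows from
Corollary~\ref{cor:morita}.
\end{proof}

\end{document}
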